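# Hydrodynamic limit from the Einstein–Boltzmann system to the Einstein–Euler equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** A self-gravitating relativistic gas with a short mean free path is expected to behave as a perfect fluid. We prove this for the Einstein–Boltzmann system on a closed three-manifold, for hard balls and, more generally, for cross-sections bounded above and below. The initial data are smooth and free of vacuum. They need not be symmetric, small, or close to local equilibrium. For small Knudsen number $\varepsilon$, the kinetic solution exists on any compact time interval on which the Einstein–Euler solution is smooth, and converges to it at rate $\varepsilon$ outside an initial layer. The proof justifies the Hilbert expansion of the metric and the distribution function to every order.

## 1. Introduction

### 1.1. The Einstein–Boltzmann system

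Let $\Sigma$ be a closed oriented three-manifold. On $[0,T]\times\Sigma$ we consider
$$
\mathrm{Ric}(g)-\tfrac12R(g)g+\Lambda_0g=\mathbf T[F],\qquad \mathbf X_gF=\frac{p^0}{\varepsilon}Q(F,F). \tag{1.1}
$$
Here $g$ is a Lorentzian metric with spacelike slices $\{t\}\times\Sigma$, $F\ge0$ is the distribution function, $\varepsilon$ is the Knudsen number, and $\Lambda_0\in\mathbb R$. The particle mass, the speed of light and $8\pi G$ equal $1$.

Since $\Sigma$ is parallelizable, we may fix a global frame $E_1,E_2,E_3$ on it. Let $e_0=N^{-1}(\partial_t-b^iE_i)$ be the future unit normal, and let $e_1,e_2,e_3$ be the Gram–Schmidt orthonormalization of the $E_i$. We write momenta as $p^ae_a$, with $p\in\mathbb R^3$, $p^0=\sqrt{1+|p|^2}$ and $\hat p=p/p^0$. For $A\in\mathfrak{so}(1,3)$ let $Z_A=A^j{}_bp^b\partial_{p^j}$. Define $\Omega_a\in\mathfrak{so}(1,3)$ by $\nabla_{e_a}e_b=(\Omega_a)^c{}_be_c$. The Liouville operator, the particle current and the stress tensor are
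$$
\mathbf X_g=p^a(e_a-Z_{\Omega_a}),\qquad I^a[F]=\int p^aF\frac{dp}{p^0},\qquad \mathbf T^{ab}[F]=\int p^ap^bF\frac{dp}{p^0}.
$$

In this frame the collision operator is that of special relativity. Put
$$
s=-(p+q)^a(p+q)_a,\qquad \varrho=\sqrt{s-4},\qquad v_\phi=\frac{\varrho\sqrt s}{4p^0q^0}.
$$
Let $(p',q')$ have the same total four-momentum as $(p,q)$, with $p'$ pointing in the direction $\omega\in\mathbb S^2$ in the centre-of-momentum frame. Let $\vartheta$ be the scattering angle. Then
$$
\begin{gathered}
Q(F,G)=Q^+(F,G)-\tfrac12F\nu[G]-\tfrac12G\nu[F],\\
Q^+(F,G)=\iint v_\phi\sigma F(p')G(q')\,d\omega dq,\qquad \nu[G]=\iint v_\phi\sigma G(q)\,d\omega dq .
\end{gathered}\tag{1.2}
$$
We assume that the cross-section is measurable and satisfies
$$
0<\sigma_-\le\sigma(\varrho,\vartheta)=\sigma(\varrho,\pi-\vartheta)\le\sigma_+<\infty. \tag{1.3}
$$
Symmetrizing $\sigma$ does not change $Q(F,F)$, and it makes $Q^+$ symmetric. Hard balls correspond to constant $\sigma$.

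Initial data consist of a Riemannian metric $\gamma$, a second fundamental form $K$ and a function $F^{\rm in}(x,p)$. They must satisfy the constraints, namely the $(0,a)$ components of the Einstein equation. These involve $F^{\rm in}$ only through $\mathbf T^{0a}=\int p^aF^{\rm in}dp$.

### 1.2. Hilbert expansion

Given a leading-order metric $\bar g$, let $h$ be the matrix of $g-\bar g$ in the frame $(\partial_t,E_i)$, and put $w=(h,\partial_th,E_ih)$. With $\tau=t/\varepsilon$, we seek
$$
w\sim\sum_{n\ge1}\varepsilon^n\big(w_n(t,x)+\tilde w_n(\tau,x)\big),\qquad F\sim\sum_{n\ge0}\varepsilon^n\big(F_n(t,x,p)+\tilde F_n(\tau,x,p)\big), \tag{1.4}
$$
where the layer terms $\tilde w_n,\tilde F_n$ decay as $\tau\to\infty$.

The leading equation $Q(F_0,F_0)=0$ makes $F_0$ a local Maxwellian. With $\psi=(1,p^0,p^1,p^2,p^3)$, we write Maxwellians as
$$
M_\lambda=e^{\lambda\cdot\psi}=e^{\lambda_*+\beta_ap^a},\qquad \lambda=(\lambda_*,\beta)\in\mathcal U:=\{\beta^a\text{ is future timelike}\}. \tag{1.5}
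$$
Here $\beta^a=u^a/\theta$, where $u$ is the four-velocity and $\theta$ is the temperature.

### 1.3. The Einstein–Euler equations

A Maxwellian has $I^a=nu^a$ and $\mathbf T^{ab}=(e+P)u^au^b+Pg^{ab}$. In terms of modified Bessel functions, $P=n\theta$ and $e+P=nK_3(1/\theta)/K_2(1/\theta)$; see [25]. The Einstein–Euler equations for this gas are
$$
\mathrm{Ric}(\bar g)-\tfrac12R(\bar g)\bar g+\Lambda_0\bar g=\mathbf T[M],\qquad \bar\nabla_aI^a[M]=0,\qquad \bar\nabla_a\mathbf T^{ab}[M]=0, \tag{1.6}
$$
where $M=M_{\lambda(t,x)}$. We prescribe the geometric data $(\gamma,K)$ and determine $M(0)$ by
$$
\int\psi M(0,x,p)\,dp=\int\psi F^{\rm in}(x,p)\,dp. \tag{1.7}
$$
By Lemma 7.1, this has a unique smooth solution when there is no vacuum. The fluid data then satisfy the same constraints as the kinetic data.

### 1.4. A brief history of the problem

For the classical Boltzmann equation, the compressible Euler limit was proved by Nishida [23] and Caflisch [4]. Lachowicz [18] included an initial layer, and Guo–Jang–Jiang [14] developed an $L^2$–$L^\infty$ approach.

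In Minkowski space, Speck–Strain [25] justified the Hilbert expansion around relativistic Euler flows. Wang–Xiao [28] made it uniform in the speed of light. Guo–Xiao [16] and Wang–Xiong–Zhang [29] treated the coupling to Maxwell's equations. These results use data prepared according to the expansion. They also compare the local Maxwellian with a global one, which restricts the variation of the temperature.

For the Einstein–Boltzmann system, Bancel–Choquet-Bruhat [2] proved local existence under strong assumptions on the kernel; see Lee–Rendall [20]. Recent work treats spatially homogeneous solutions [19] and fixed cosmological backgrounds [26]. The fluid approximation has long been used formally; see [11], and [24] for a recent study with a simplified collision term. To our knowledge, the limit from (1.1) to (1.6) has not been proved before, even for prepared data.

### 1.5. Main results

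We make two assumptions.

**(A)** The data $(\gamma,K,F^{\rm in})$ are smooth and satisfy the constraints. Moreover $F^{\rm in}\in C^\infty(\Sigma;\mathcal S(\mathbb R^3))$, $F^{\rm in}\ge0$, and $F^{\rm in}(x,\cdot)\not\equiv0$ for every $x$.

**(B)** $(\bar g,M)$ is a smooth solution of (1.6)–(1.7) on $[0,T]\times\Sigma$ with data $(\gamma,K)$, written as $\bar g=-\bar N^2dt^2+\bar\gamma_t$.

The norm $\|\cdot\|_{r,k}$, defined in Section 1.8, controls $r$ derivatives in $(x,p)$ with weight $(p^0)^k$.

**Theorem 1.1.** *Assume (1.3), (A) and (B). There is $k_0$ such that, for each $k\ge k_0$, there are smooth profiles (1.4), with exponentially decaying layer terms, which have the following property.*

*For all integers $r\ge6$ and $J\ge0$ there are $\varepsilon_0,C>0$ such that, for $0<\varepsilon\le\varepsilon_0$, system (1.1) has a classical solution $(g^\varepsilon,F^\varepsilon)$ on $[0,T]\times\Sigma$ with data $(\gamma,K,F^{\rm in})$. It satisfies $F^\varepsilon\ge0$ and, for $0\le t\le T$,*
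$$
\Big\|w^\varepsilon-\sum_{n=1}^J\varepsilon^n(w_n+\tilde w_n)\Big\|_{H^r}+\Big\|F^\varepsilon-\sum_{n=0}^J\varepsilon^n(F_n+\tilde F_n)\Big\|_{r,k}\le C\varepsilon^{J+1}. \tag{1.8}
$$
*The pair $(w^\varepsilon,F^\varepsilon)$ is the unique solution in $C([0,T];H^r\times H^r_k)$ of the wave-gauge problem (3.2).*

**Theorem 1.2.** *For these solutions there are $C,c>0$, independent of $\varepsilon$, such that for $0\le t\le T$,*
$$
\|g^\varepsilon-\bar g\|_{H^{r+1}}+\|\partial_t(g^\varepsilon-\bar g)\|_{H^r}+\Big\|\int\psi(F^\varepsilon-M)\,dp\Big\|_{H^r}\le C\varepsilon,
$$
$$
\|F^\varepsilon-M\|_{r,k}\le C\big(\varepsilon+e^{-ct/\varepsilon}\big).
$$

**Remark 1.3.** For all data satisfying (A), assumption (B) holds for some $T>0$ by the local theory of (1.6) [6]. In a smooth globally hyperbolic development, every compact set to the future of $\Sigma$ lies in a slab of the form (B) [3]. The limit therefore holds throughout the smooth future development of the fluid.

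**Remark 1.4.** For $t>0$, (1.8) gives $\varepsilon^{-1}(F^\varepsilon-M)\to F_1$, where
$$
2p^0Q(M,F_1)=M\big(p^a\bar\nabla_a\lambda_*+p^ap^b\bar\nabla_a\beta_b\big).
$$
Thus the rate $\varepsilon$ for $F^\varepsilon$ is optimal unless $\lambda_*$ is locally constant and $\beta$ is a Killing field.

**Remark 1.5.** The variation of the temperature and the size of the fluid velocity are unrestricted. We do not treat vacuum or shocks, and the speed of light is fixed.

### 1.6. Main difficulties and strategy of the proof

The plan comes from Wang–Xiao [28]. Lorentz transformations reduce collision estimates to a rest frame. Uniform bounds on the inverse linearized operator, together with linear symmetric hyperbolic systems, give the coefficients of the expansion. One then estimates the remainder. Three difficulties arise for (1.1).

First, the system is quasilinear, so many momentum derivatives of $F$ are needed. These are delicate for the relativistic collision operator [15]. In an orthonormal frame, however, the gravitational force is a combination of the fields $Z_A$ with bounded coefficients. These fields obey a chain rule with $Q$, found by Cao–Li [5] and used for homogeneous Einstein–Boltzmann solutions in [19]. Differentiating only with the $E_i$ and the $Z_A$ therefore loses no momentum weight.

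Second, a general spacetime has no global Maxwellian. The logarithmic derivative of $M$ along trajectories grows like $p^0$, while the collision frequency is bounded. We prove that the gain operator is small at high energies in $L^2$ with a large polynomial weight. Combined with Caflisch's decomposition [4], this gives a linear estimate uniform in $\varepsilon$. The use of polynomial weights follows Gualdani–Mischler–Mouhot [12]. The nonlinear estimate then closes in $\varepsilon$-weighted Sobolev norms, as in geometric optics [13].

Third, the constraints prevent us from adjusting the data freely. We keep the data fixed and construct the initial layer to all orders. This requires exponential relaxation for the homogeneous equation with large data. For related results see [1, 17, 22, 27].

### 1.7. Organization of the paper

Section 2 collects facts about collisions, and Section 3 reduces (1.1) to an evolution system. Section 4 contains the collision estimates. The expansion is constructed in Section 5 and justified in Section 6. The appendix proves two facts about Maxwellians.

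### 1.8. Notations

For functions of $p$, let $|F|_k=\|(p^0)^kF\|_{L^2}$ and $|F|_{1,m}=\int(p^0)^m|F|\,dp$. The corresponding spaces are $L^2_k$ and $L^1_m$, and $(\cdot,\cdot)_k$ is the inner product of $L^2_k$.

The letter $Z$ denotes one of the six fields $p^0\partial_{p^j}$ and $p^i\partial_{p^j}-p^j\partial_{p^i}$. The letter $D$ denotes one of the nine fields $E_i,Z$, and $D^\alpha$ is a product of $|\alpha|$ of them. The space $H^r_k$ has norm
$$
\|F\|_{r,k}=\sum_{|\alpha|\le r}\big\|\,|D^\alpha F|_k\big\|_{L^2(\Sigma)}.
$$
Replacing $L^2(\Sigma)$ by $C(\Sigma)$ defines $C^r_k$, and $C^\infty_k=\bigcap_rC^r_k$.

The class $\mathcal D$ consists of the smooth functions of $\tau\ge0$, with values in $C_k^\infty$ or $C^\infty(\Sigma)$, whose $C^r_k$ or $C^r$ norms all decay exponentially. The rate may depend on $r$. Unless stated otherwise $k\ge4$, and the constants in $\lesssim$ are independent of $\varepsilon$.

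## 2. Preliminaries

The following facts are standard [10, 11]. The collision measure
$$
d\mu:=v_\phi\sigma\,d\omega dqdp=\tfrac12s\sigma\,\delta^{(4)}(p+q-p'-q')\frac{dp\,dq\,dp'dq'}{p^0q^0p'^0q'^0} \tag{2.1}
$$
is Lorentz invariant. It is also invariant under $p\leftrightarrow q$, under $p'\leftrightarrow q'$, and under $(p,q)\leftrightarrow(p',q')$. Moreover,
$$
\frac{|p-q|^2}{p^0q^0}\le\varrho^2<s\le4p^0q^0,\qquad v_\phi\le1, \tag{2.2}
$$
$$
p'^0=\frac{p^0+q^0}2+\frac{\varrho}{2\sqrt s}(p+q)\cdot\omega. \tag{2.3}
$$
Thus, if $\omega$ is uniformly distributed, $p'^0$ is uniformly distributed on an interval centred at $(p^0+q^0)/2$. The symmetries of $\mu$ give
$$
\int\psi\,Q(F,G)\,dp=0. \tag{2.4}
$$

**Lemma 2.1** (cf. [5]). *One has*
$$
ZQ(F,G)=Q(ZF,G)+Q(F,ZG)-\frac{Zp^0}{p^0}Q(F,G). \tag{2.5}
$$
*The function $Zp^0/p^0$ is a polynomial in $\hat p$, and $Z$ preserves such polynomials.*

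*Proof.* By (2.1), $[p^0Q(F,G)]\circ\Lambda=p^0Q(F\circ\Lambda,G\circ\Lambda)$ for every proper orthochronous Lorentz transformation $\Lambda$. Differentiate along a one-parameter group. For the boost $Z=p^0\partial_{p^j}$ we have $Zp^0/p^0=\hat p^j$ and $Z\hat p^i=\delta^{ij}-\hat p^i\hat p^j$. Rotations fix $p^0$ and act linearly on $\hat p$. ∎

For $\lambda\in\mathcal U$, define
$$
\mathcal L_\lambda F=2Q(M_\lambda,F),\qquad L_\lambda f=-M_\lambda^{-1/2}\mathcal L_\lambda(M_\lambda^{1/2}f).
$$
With $\varphi=f/\sqrt{M_\lambda}$,
$$
(L_\lambda f,f)_0=\frac14\int M_\lambda(p)M_\lambda(q)\big(\varphi(p')+\varphi(q')-\varphi(p)-\varphi(q)\big)^2d\mu. \tag{2.6}
$$
The operator $L_\lambda$ is self-adjoint and nonnegative on $L^2$. It is bounded, because (2.6) is at most $4\int\nu[M_\lambda]f^2dp$. Let $P_\lambda$ be the orthogonal projection onto the span of $\psi\sqrt{M_\lambda}$.

**Lemma 2.2.** *For each $\lambda\in\mathcal U$ there is $\zeta_\lambda>0$ such that $(L_\lambda f,f)_0\ge\zeta_\lambda|(I-P_\lambda)f|_0^2$.*

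*Proof.* For $\sigma=1$ and a Maxwellian at rest, this is the known hard-ball spectral gap [9, 10]; see also [25] and [28, Proposition 4.13]. The form (2.6) is monotone in $\sigma$ and Lorentz invariant. A fixed boost changes the $L^2(M_\lambda dp)$ distance from $\varphi$ to the span of $\psi$ by a bounded factor. This gives the general case. ∎

## 3. Reformulation of the Einstein–Boltzmann system

We use the wave gauge relative to $\bar g$. Let $\Xi^\mu=g^{\alpha\beta}(\Gamma^\mu_{\alpha\beta}[g]-\Gamma^\mu_{\alpha\beta}[\bar g])$. The reduced Einstein equation is
$$
\mathrm{Ric}_{\mu\nu}-\nabla_{(\mu}\Xi_{\nu)}=\mathbf T_{\mu\nu}-\tfrac12(\operatorname{tr}_g\mathbf T)g_{\mu\nu}+\Lambda_0g_{\mu\nu}. \tag{3.1}
$$
Its principal part is $-\frac12g^{\alpha\beta}\bar\nabla_\alpha\bar\nabla_\beta g_{\mu\nu}$. In the variables $w=(h,h_0,h_i)$ it becomes
$$
\partial_th=h_0,\qquad -g^{00}\partial_th_0-2g^{0i}E_ih_0-g^{ij}E_ih_j=B_0,\qquad g^{ij}(\partial_th_j-E_jh_0)=0,
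$$
where $B_0$ is a smooth function of $(t,x,w,\mathbf T^{ab}[F])$. This system is symmetric hyperbolic for $|w|\le\delta_0$, with $\delta_0$ small.

Multiplying the Boltzmann equation by $N/p^0$, we obtain
$$
\begin{cases}
\partial_tw+A^i(w)E_iw=B(w,\mathbf T[F]),\\
\partial_tF+X(w)F=\varepsilon^{-1}N(w)Q(F,F),\\
(w,F)|_{t=0}=(0,F^{\rm in}).
\end{cases}\tag{3.2}
$$
All coefficients are smooth in $(t,x,w)$, and we suppress $(t,x)$. There is a positive definite $A^0(w)$ for which each $A^0A^i$ is symmetric. The lapse $N$ is bounded above and below, and $B(0,\mathbf T[M])=0$. Since $e_a$ and $\Omega_a$ are functions of $(t,x,w)$,
$$
X(w)=\sum_D\big(a_D(w)+a_{D,j}(w)\hat p^j\big)D. \tag{3.3}
$$

The identities $\nabla_aI^a=\int\mathbf X_gF\,dp/p^0$ and $\nabla_a\mathbf T^{ab}=\int p^b\mathbf X_gF\,dp/p^0$ show that the fluid equations in (1.6) read $\int\psi(\partial_t+X(0))M\,dp=0$.

**Lemma 3.1.** *Let $r\ge6$. If $(w,F)\in C([0,T];H^r\times H^r_k)$ solves (3.2) with $|w|\le\delta_0$, then $(\bar g+h,F)$ solves (1.1) with data $(\gamma,K,F^{\rm in})$.*

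*Proof.* We have $\partial_t(h_i-E_ih)=0$, so $h_i=E_ih$ and (3.1) holds. The equations and Sobolev embedding give $g\in C^3$ and $F\in C^1$. By (2.4), $\nabla_a\mathbf T^{ab}=0$. The Bianchi identity then gives $\Box_g\Xi_\nu+\mathrm{Ric}_\nu{}^\mu\Xi_\mu=0$.

At $t=0$ the metrics $g$ and $\bar g$ agree to first order. Hence $g$ induces $(\gamma,K)$, and $\Xi=0$ there. The constraints and (3.1) give $\nabla_{e_0}\Xi=0$ at $t=0$, as usual [6]. Thus $\Xi\equiv0$. ∎

We record two properties of the transport operator. Suppose that $w$ is bounded in $H^r$, with $r\ge6$ and $|w|\le\delta_0$. Then $X(w)$ is $C^1$ in $(x,p)$, grows at most linearly in $p$, and has bounded divergence. Hence $L^2_k$ solutions of $(\partial_t+X(w))F=S$ are unique and are given by characteristics. For every $k\ge0$ they satisfy
$$
\frac d{dt}\|F\|_{0,k}^2\le C\|F\|_{0,k}^2+2\int_\Sigma(S,F)_k\,dx. \tag{3.4}
$$

Next, let $a=a(x)$, let $\chi$ be a polynomial in $\hat p$, and let $|\alpha|\le r$. Then
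$$
\|[D^\alpha,a\chi D]F\|_{0,k}\lesssim\min\big\{\|a\|_{C^r}\|F\|_{|\alpha|,k},\ \|a\|_{H^r}\|F\|_{r,k}\big\}. \tag{3.5}
$$
Indeed, the bracket of two of our fields is a combination of them with smooth coefficients depending only on $x$. Each term of the commutator thus has at most $|\alpha|+1$ derivatives in total, and at most $|\alpha|$ on each factor. For the second bound, one factor has at most $r-2$ derivatives. We estimate it by $H^2(\Sigma)\subset L^\infty(\Sigma)$, which also holds for $L^2_k$-valued functions.

## 4. Uniform estimates on the collision operators

### 4.1. Bilinear estimates

**Lemma 4.1.** *If $\varphi,\chi\ge0$ depend only on the energy, then for almost every $p$,*
$$
Q^+(\varphi,\chi)(p)\le\frac{C\sigma_+}{(p^0)^2}\iint_{y,z\ge1,\ y+z\ge p^0}\varphi(y)\chi(z)\,yz\min(y,z)\,dydz. \tag{4.1}
$$

*Proof.* We may take $\sigma=1$. For a total four-momentum $P=(E,\mathbf P)$, let $I(P)$ be the interval of energies in (2.3). By (2.1) and (2.3),
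$$
\int\delta^{(4)}(P-p'-q')\varphi(p'^0)\chi(q'^0)\frac{dp'dq'}{p'^0q'^0}=\frac{\varrho}{2\sqrt s}\int\varphi\chi\,d\omega=\frac{2\pi}{|\mathbf P|}\int_{I(P)}\varphi(y)\chi(E-y)\,dy.
$$
Test the radial function $Q^+(\varphi,\chi)$ against a radial function. Apply this identity to both pairs in (2.1), and use $d^4P=4\pi|\mathbf P|^2d|\mathbf P|\,dE$. This gives
$$
Q^+(\varphi,\chi)(p)=\frac{2\pi^2}{p^0|p|}\iint\varphi(y)\chi(z)\Big(\int s\,d|\mathbf P|\Big)dydz.
$$
Here $E=y+z$, and the inner integral is restricted by $p^0,y\in I(P)$.

Since $|\mathbf P|=|p+q|=|p'+q'|$, the triangle inequality confines $|\mathbf P|$ to a set of length at most $2\min(|p|,y,z)$. Also $s\le4yz$. Finally, $\min(|p|,y,z)/|p|\le\sqrt2\min(y,z)/p^0$. ∎

**Lemma 4.2.** *One has*
$$
|Q^+(F,G)|_k+|F\nu[G]|_k\lesssim|F|_k|G|_k, \tag{4.2}
$$
$$
|Q^+(F,G)|_k\lesssim|F|_k|G|_{1,2k}. \tag{4.3}
$$

*Proof.* For positive $\varphi,\chi$, the Cauchy–Schwarz inequality gives
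$$
|Q^+(F,G)|^2\le Q^+(\varphi,\chi)\,Q^+(F^2/\varphi,G^2/\chi).
$$
Take $\varphi=(p^0)^{-2k}$ and integrate, using the symmetry of $\mu$. For $R\ge0$ we obtain
$$
|\mathbf 1_{p^0>R}Q^+(F,G)|_k^2\le4\pi\sigma_+\sup_{p^0>R}\big[(p^0)^{2k}Q^+(\varphi,\chi)\big]\,|F|_k^2\int\frac{G^2}\chi dp. \tag{4.4}
$$
If $\chi=\varphi$, we may restrict (4.1) to $y\ge z$, where $y\ge p^0/2$. Then $Q^+(\varphi,\varphi)\lesssim(p^0)^{-2k}$. Since $|\nu[G]|\lesssim|G|_{1,0}\lesssim|G|_k$, this proves (4.2).

For (4.3), let $H\in L^2_{-k}$. Then
$$
\Big|\int Q^+(F,G)H\,dp\Big|\lesssim\int|G(q)|\,\mathcal I_q\frac{dq}{q^0},\qquad \mathcal I_q=\iint\varrho\sqrt s\,|F(p)||H(p')|\,d\omega\frac{dp}{p^0}.
$$
First take $q=0$, and put $y=p^0$, $z=p'^0$. Then $\varrho\sqrt s=2|p|$, and $z$ is uniformly distributed on $[1,y]$. Let $f(y)$ and $\eta(z)$ be the $L^2(\mathbb S^2)$ norms of $F$ and $H$ on these energy shells. For fixed $y,z$, the directions of $p$ and $p'$ are each uniformly distributed, by rotation invariance. Hence
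$$
\mathcal I_0\lesssim\iint_{1\le z\le y}yf(y)\eta(z)\,dzdy.
$$

Note that $|F|_k^2=\int f^2y^{2k+1}\sqrt{y^2-1}\,dy$, and similarly for $H$. The region $z\le2$ contributes at most $C|F|_k|H|_{-k}$, by Cauchy–Schwarz in each variable. The rest is at most
$$
\int_2^\infty y^{k+1}f(y)\,\frac1y\int_2^yz^{1-k}\eta(z)\,dz\,dy\lesssim|F|_k|H|_{-k},
$$
by Hardy's inequality.

For general $q$, boost to its rest frame. This preserves $dp/p^0$ and changes energies by a factor of at most $2q^0$. Thus $\mathcal I_q\lesssim(q^0)^{2k+1}|F|_k|H|_{-k}$, and (4.3) follows. ∎

By density, (2.5) holds whenever $F,G,ZF,ZG\in L^2_k$. For $|\alpha|\ge1$ it gives
$$
|D^\alpha Q(F,G)-Q(D^\alpha F,G)-Q(F,D^\alpha G)|_k\lesssim\sum_{\substack{|\alpha'|+|\alpha''|\le|\alpha|\\|\alpha'|,|\alpha''|<|\alpha|}}|D^{\alpha'}F|_k|D^{\alpha''}G|_k. \tag{4.5}
$$
In particular, $Q$ is a bounded bilinear map on each $C^r_k$, and on $H^r_k$ for $r\ge6$.

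**Lemma 4.3.** *If $F\ge0$, $\int F\,dp\ge m>0$ and $\int F(p^0+\log^+F)\,dp\le A$, then $\nu[F]\ge\nu_*(m,A)>0$.*

*Proof.* The hypotheses give $R,\eta>0$ such that each of the sets $\{q^0>R\}$ and $\{|q-p|<\eta\}$ carries mass at most $m/4$, uniformly in $p$. Outside these sets, (2.2) and $p^0\le R+|p-q|$ give
$$
v_\phi\ge\frac{|p-q|^2}{4(p^0q^0)^2}\ge\frac{\eta^2}{4R^2(R+\eta)^2}.\qquad∎
$$

### 4.2. Uniform estimates on $\mathcal L$ and $\mathcal L^{-1}$

Let $\mathcal U_0\subset\mathcal U$ be the compact set of values of $\lambda(t,x)$. There are $\nu_0,C_0,\delta>0$ such that $\nu[M_\lambda]\ge\nu_0$ and $M_\lambda\le C_0e^{-\delta p^0}$ for $\lambda\in\mathcal U_0$. Write
$$
\mathcal L_\lambda=-\nu[M_\lambda]+\mathcal K_\lambda,\qquad \mathcal K_\lambda F=2Q^+(F,M_\lambda)-M_\lambda\nu[F].
$$

**Lemma 4.4.** *There is $k_0\ge4$ such that, for each $k\ge k_0$ and a suitable $R$, the operators $\mathcal A_\lambda=\mathbf 1_{p^0\le R}\mathcal K_\lambda$ and $\mathcal B_\lambda=\mathcal L_\lambda-\mathcal A_\lambda$ satisfy*
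$$
(\mathcal B_\lambda F,F)_k\le-\frac{\nu_0}2|F|_k^2,\qquad |M_\lambda^{-1/2}\mathcal A_\lambda F|_0\lesssim|F|_k, \tag{4.6}
$$
*uniformly for $\lambda\in\mathcal U_0$.*

*Proof.* Use (4.4) with $G=M_\lambda$ and $\chi=e^{-\delta p^0}$. By (4.1),
$$
(p^0)^{2k}Q^+(\varphi,\chi)\le\frac C{k-1}\int_1^\infty z^2e^{-\delta z}\Big(\frac{p^0}{\max(1,p^0-z)}\Big)^{2k-2}dz,
$$
with $C$ independent of $k$. The ratio is at most $1+z$, and tends to $1$ as $p^0\to\infty$. Also $|\mathbf 1_{p^0>R}M_\lambda|_k\to0$ uniformly as $R\to\infty$. Dominated convergence gives
$$
\limsup_{R\to\infty}\sup_{\lambda\in\mathcal U_0}\|\mathbf 1_{p^0>R}\mathcal K_\lambda\|_{L^2_k\to L^2_k}\le\frac{C'}{\sqrt{k-1}},
$$
with $C'$ independent of $k$. Choose $k_0$, and then $R$, so that this operator norm is at most $\nu_0/2$. The second bound in (4.6) follows from (4.2), since $M_\lambda$ is bounded below on $\{p^0\le R\}$. ∎

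From now on $k\ge k_0$ is fixed. Let $Y=\{F\in L^2_k:\int\psi F\,dp=0\}$. Let $\Pi_\lambda$ be the projection onto the span of $\psi M_\lambda$ along $Y$.

**Lemma 4.5.** *There is $c>0$ such that $\|e^{\tau(\mathcal L_\lambda-\Pi_\lambda)}\|_{L^2_k\to L^2_k}\lesssim e^{-c\tau}$ for all $\tau\ge0$ and $\lambda\in\mathcal U_0$.*

*Proof.* Fix $\lambda$ and omit it from the notation. Since $\mathcal L\Pi=\Pi\mathcal L=0$, it suffices to consider $F\in Y$. We have $e^{\tau\mathcal L}F=G+\sqrt Mf$, where
$$
G=e^{\tau\mathcal B}F,\qquad \partial_\tau f=-Lf+M^{-1/2}\mathcal AG,\qquad f(0)=0.
$$
By (4.6), $|G|_k\le e^{-\nu_0\tau/2}|F|_k$. Lemma 2.2 then gives exponential decay of $(I-P)f$. Conservation gives $\int\psi\sqrt Mf\,dp=-\int\psi G\,dp$, so $|Pf|_0\lesssim|G|_k$. This proves the bound for fixed $\lambda$.

By (4.2), $\mathcal L_\lambda-\Pi_\lambda$ is norm continuous in $\lambda$. Exponential decay persists under small bounded perturbations, so compactness of $\mathcal U_0$ makes the constants uniform. ∎

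**Proposition 4.6.** *Fix $t$, write $\mathcal L=\mathcal L_{\lambda(t,x)}$, and let $a\in C^\infty(\Sigma)$ be positive. Consider*
$$
\partial_\tau u=a\big(\mathcal Lu+2Q(G,u)\big)+S. \tag{4.7}
$$

*(i) If $\sup_x|G|_k$ decays exponentially, then, uniformly in $x$,*
$$
|u(\tau)|_k\lesssim e^{-c\tau}|u(0)|_k+\int_0^\tau e^{-c(\tau-\tau')}\Big(|S|_k+\Big|\int\psi u\,dp\Big|\Big)d\tau'. \tag{4.8}
$$

*(ii) If $u(0)\in C^\infty_k$, and $G$, $S$ and $\int\psi u\,dp$ belong to $\mathcal D$, then $u\in\mathcal D$.*

*(iii) For every $r$, $\mathcal L$ is invertible on $Y^r=\{u\in C^r_k:\int\psi u\,dp=0\}$, and its inverse is smooth in $t$.*

*Proof.* For (i), write $\mathcal L=(\mathcal L-\Pi)+\Pi$, and use Duhamel's formula with Lemma 4.5. Gronwall's inequality absorbs the term containing $G$, because $\int_0^\infty|G|_k\,d\tau$ is bounded.

For (ii), note that (4.7) is a linear ODE in each $C^r_k$. By (4.5), $D^\alpha u$ solves (4.7) with a source bounded by
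$$
|D^\alpha S|_k+C\sum_{|\alpha'|<|\alpha|}|D^{\alpha'}u|_k.
$$
If $D^\alpha$ contains only the $E_i$, the moments of $D^\alpha u$ decay by hypothesis. Otherwise we may write $D^\alpha=ZD^{\alpha'}$, since $Z$ commutes with the $E_i$. Integration by parts then gives $|\int\psi D^\alpha u\,dp|\lesssim|D^{\alpha'}u|_k$. Induction on $|\alpha|$ in (4.8) proves (ii).

With $a=1$ and $G=S=0$, the same induction shows that $e^{\tau\mathcal L}$ decays exponentially in operator norm on $Y^r$. Hence $\mathcal L^{-1}=-\int_0^\infty e^{\tau\mathcal L}d\tau$. The space $Y^r$ does not depend on $t$, and $\mathcal L$ is smooth in $t$ in operator norm. This proves (iii). ∎

## 5. Construction of the Hilbert expansion

### 5.1. The leading initial layer

**Proposition 5.1.** *Let $F^0\in\mathcal S(\mathbb R^3)$ be nonnegative and nonzero, and let $M^0$ be the Maxwellian with the same $\psi$-moments. The solution of $\partial_\tau F=Q(F,F)$, $F(0)=F^0$, is global in $L^2_k$, and $|F(\tau)-M^0|_k\to0$ as $\tau\to\infty$.*

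*Proof.* **Step 1: uniform bounds.** For every $m\ge0$, $Q$ is bounded on $L^2_k\cap L^1_m$, by (4.2) and $p'^0\le p^0+q^0$. There is therefore a local solution in this space, and it conserves the $\psi$-moments. Write $F=F_+-F_-$. Since $Q^+(F,F)\ge-2Q^+(F_+,F_-)$,
$$
-(Q(F,F),F_-)_k\lesssim|F|_k|F_-|_k^2. \tag{5.1}
$$
Gronwall's inequality gives $F\ge0$.

For $\tau_1<\tau_2$, the entropy inequality reads
$$
\Big[\int F\log F\,dp\Big]_{\tau_1}^{\tau_2}+\int_{\tau_1}^{\tau_2}\mathfrak D\,d\tau\le0,\qquad \mathfrak D=\int\Big(\sqrt{F(p')F(q')}-\sqrt{F(p)F(q)}\Big)^2d\mu. \tag{5.2}
$$
To justify it, apply the usual symmetrization to $F_\eta=F+\eta e^{-p^0}$, with $0<\eta<1$. We have $|\log F_\eta|\le|\log\eta|+p^0+F$. Replacing $Q(F,F)$ by $Q(F_\eta,F_\eta)$ thus costs $O(\eta(1+|\log\eta|))$. Now let $\eta\to0$ and use Fatou's lemma.

Since $-F\log F\le Fp^0+e^{-p^0}$, (5.2) bounds $\int F\log^+F\,dp$. Lemma 4.3 gives $\nu[F]\ge\nu_*$, with $\nu_*$ depending only on $F^0$.

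By (2.3) and convexity, $\int(p'^0)^md\omega\le4\pi(p^0+q^0)^m/(m+1)$. For integers $m\ge2$ this gives the Povzner-type bound (cf. [19, 27])
$$
\frac d{d\tau}|F|_{1,m}\le\Big(\frac{8\pi\sigma_+}{m+1}|F|_{1,0}-\nu_*\Big)|F|_{1,m}+C_m|F|_{1,1}|F|_{1,m-1}.
$$
Fix $m\ge4k$ so large that the bracket is negative. Since $|F|_{1,m-1}\lesssim|F|_{1,m}^{1-1/m}$, the moment $|F|_{1,m}$ is bounded in time.

For $A>1$, split one argument of $Q^+$ into $F\mathbf 1_{F>A}+F\mathbf 1_{F\le A}$. By (4.3) and symmetry,
$$
|Q^+(F,F)|_k\lesssim|F|_k|F\mathbf 1_{F>A}|_{1,2k}+|F|_{1,2k}|F\mathbf 1_{F\le A}|_k\lesssim\frac{|F|_k}{\sqrt{\log A}}+\sqrt A.
$$
The last step uses the bounds on $\int F\log^+F\,dp$ and $|F|_{1,4k}$. For large $A$ we obtain $\frac d{d\tau}|F|_k\le-\frac{\nu_*}2|F|_k+C$. Hence $F$ is global and bounded in $L^2_k\cap L^1_m$.

**Step 2: convergence along a sequence.** Choose $\tau_n\to\infty$ such that $\mathfrak D(\tau_n)\to0$ and $f_n:=F(\tau_n)\rightharpoonup f$ in $L^2_k$. Then $f\ge0$ has the same moments as $F^0$. By Cauchy–Schwarz,
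$$
\int|f_n(p')f_n(q')-f_n(p)f_n(q)|\,d\mu\to0. \tag{5.3}
$$

We prove almost everywhere convergence by a simple form of the compactness of the gain term; compare [1, 21]. For $j\ge2$, let $\chi_j$ be the indicator of the set where both $-p^ap'_a$ and $-p^aq'_a$ lie in $I_j=[1+1/j,j]$. Define
$$
B_{j,p}(f)=\int\chi_jf(p')f(q')\,\delta^{(4)}(p+q-p'-q')\frac{dq\,dp'dq'}{q^0p'^0q'^0}.
$$
Define $b_{j,p}(f)$ in the same way, with $f(q)$ in place of $f(p')f(q')$. By (5.3), after passing to a subsequence,
$$
B_{j,p}(f_n)-f_n(p)\,b_{j,p}(f_n)\to0\qquad\text{for all }j\text{ and almost all }p. \tag{5.4}
$$
The linear functional $b_{j,p}$ has a bounded kernel, so $b_{j,p}(f_n)\to b_{j,p}(f)$. As $j\to\infty$, this kernel increases to $2\pi\varrho/(q^0\sqrt s)$. Thus, for each $p$, we have $b_{j,p}(f)>0$ when $j$ is large.

To treat $B_{j,p}$, pass to the rest frame of $p$. Let $y,z$ be the energies and $\omega_1,\omega_2$ the directions of $p',q'$. The mass-shell condition on $q$ becomes $p'\cdot q'=(y-1)(z-1)$. With $\xi(y)=\sqrt{(y-1)/(y+1)}$, integration in $q$ gives
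$$
B_{j,p}(f)=\int_{I_j^2}\int_{\mathbb S^2\times\mathbb S^2}\delta\big(\omega_1\cdot\omega_2-\xi(y)\xi(z)\big)f(y,\omega_1)f(z,\omega_2)\,d\omega_1d\omega_2\,dydz.
$$
By the Funk–Hecke formula, this form acts on spherical harmonics of degree $l$ through the kernel $2\pi P_l(\xi(y)\xi(z))$ on $I_j^2$. Here $P_l$ is the Legendre polynomial. Since $|P_l|\le1$ and $P_l\to0$ on $(-1,1)$, the Hilbert–Schmidt norms of these kernels tend to zero. The form is therefore compact on $L^2(I_j\times\mathbb S^2)$, and $B_{j,p}(f_n)\to B_{j,p}(f)$.

Now (5.4) shows that $f_n$ converges almost everywhere, necessarily to $f$. By (5.3) and Fatou's lemma, $f(p')f(q')=f(p)f(q)$ holds $\mu$-almost everywhere. Lemmas 7.1 and 7.2 give $f=M^0$.

**Step 3: full convergence.** Almost everywhere convergence and the $L^2_k$ bound give $\int f_n\log f_n\,dp\to\int M^0\log M^0dp$, by Vitali's theorem. By (5.2) and conservation, $\int F\log(F/M^0)\,dp\to0$ as $\tau\to\infty$. The Csiszár–Kullback inequality and the moment bound imply that $G=F-M^0$ tends to zero in $L^1_{2k}$. Finally,
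$$
\partial_\tau G+\nu[F]G=Q^+(F+M^0,G)-M^0\nu[G].
$$
The right side tends to zero in $L^2_k$ by (4.3), and $\nu[F]\ge\nu_*$. Hence $|G|_k\to0$. ∎

In the layer equations below, $M$ and $\mathcal L$ are evaluated at $t=0$, and $a=\bar N(0,\cdot)$.

**Proposition 5.2.** *The solution of*
$$
\partial_\tau\tilde F_0=a\big(\mathcal L\tilde F_0+Q(\tilde F_0,\tilde F_0)\big),\qquad \tilde F_0(0)=F^{\rm in}-M, \tag{5.5}
$$
*belongs to $\mathcal D$ and satisfies $\int\psi\tilde F_0\,dp=0$.*

*Proof.* The moments vanish by (1.7) and (2.4). Proposition 5.1, applied to $M+\tilde F_0$, gives $|\tilde F_0(\tau,x)|_k\to0$ for each $x$.

By Lemma 4.5 and (4.2), there is a fixed open ball about $0$ in $Y$ from which solutions of (5.5) decay exponentially, uniformly in $x$. Each trajectory enters this ball. By continuous dependence, the trajectories at nearby points lie in it at the same time. Since $\Sigma$ is compact, $\sup_x|\tilde F_0|_k$ decays exponentially.

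Equation (5.5) is locally solvable in each $C^r_k$. For $|\alpha|\ge1$, the function $D^\alpha\tilde F_0$ solves (4.7) with $G=\tilde F_0$. By (4.5), the source is bounded by terms linear and quadratic in lower derivatives of $\tilde F_0$. The induction in the proof of Proposition 4.6(ii) therefore gives global existence and exponential decay in each $C^r_k$. ∎

### 5.2. The higher-order terms

Put $\kappa(t)=1+\varepsilon^{-1}e^{-ct/\varepsilon}$, so that $\int_0^T\kappa\,dt\lesssim1$.

**Proposition 5.3.** *There are smooth profiles in (1.4), with $F_0=M$ and layer terms in $\mathcal D$, which have the following property. For $J\ge1$ and small $\varepsilon$, the sum $(w^{\rm ap},F^{\rm ap})$ of the terms with $n\le J$ equals $(0,F^{\rm in})$ at $t=0$. It solves the equations in (3.2) with errors $\mathcal R_w,\mathcal R_F$ added to their right sides. For every $r$ there is $c>0$ such that, on $[0,T]$,*
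$$
\begin{gathered}
\|\mathcal R_w\|_{C^r}+\|\mathcal R_F\|_{C^r_k}\lesssim\varepsilon^J,\qquad \|w^{\rm ap}\|_{C^r}\lesssim\varepsilon,\\
\|F^{\rm ap}-M\|_{C^r_k}+\|Q(F^{\rm ap},F^{\rm ap})\|_{C^r_k}\lesssim\varepsilon\kappa(t).
\end{gathered}\tag{5.6}
$$

*Proof.* Write $[\cdot]_n$ for the Taylor coefficient of $\varepsilon^n$. Let $U=(w,F)$, $U_0=(0,M)$ and $\tilde U_0=(0,\tilde F_0)$.

**Step 1: the interior equations.** Put $\mathcal T(w)=N(w)^{-1}(\partial_t+X(w))$. For the series $U^{\rm o}=\sum\varepsilon^nU_n$ we require
$$
[\partial_tw+A^iE_iw-B]_n=0,\qquad \int\psi\,[\mathcal T(w)F]_n\,dp=0, \tag{5.7}
$$
$$
\mathcal LF_n=[\mathcal T(w)F]_{n-1}-\sum_{i=1}^{n-1}Q(F_i,F_{n-i}),\qquad n\ge1. \tag{5.8}
$$
For $n=0$, (5.7) holds by (B).

Suppose that these equations hold below order $n$. Then the right side of (5.8) has zero moments. By Proposition 4.6(iii), (5.8) is solved by
$$
F_n=M\psi\cdot\lambda_n+F_n^\perp,
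$$
where $F_n^\perp$ is known, smooth and has zero moments, and $\lambda_n(t,x)$ is free.

Now (5.7) is a linear system for $(w_n,\lambda_n)$ with smooth coefficients and sources. The first equation contains no derivative of $\lambda_n$, and the second contains no derivative of $w_n$. After multiplication by $\bar N$, the principal part of the second is
$$
\Big(\int\psi\otimes\psi\,M\,dp\Big)\partial_t\lambda_n+\Big(\int\psi\otimes\psi\,V^iM\,dp\Big)E_i\lambda_n,
$$
where $V^i$ is the coefficient of $E_i$ in $X(0)$. The first matrix is positive definite, so the coupled system is symmetrizable hyperbolic. It has a smooth solution on $[0,T]$ for any smooth prescribed values of $w_n(0)$ and $\int\psi F_n(0)\,dp$.

**Step 2: the layer equations.** Write (3.2) as $\varepsilon\partial_tU=\Phi(\varepsilon,t,U)$, where
$$
\Phi=\big(\varepsilon(B-A^iE_iw),\ N(w)Q(F,F)-\varepsilon X(w)F\big).
$$
For $|w|<\delta_0$, $\Phi$ is smooth in $(\varepsilon,t,U)$ from $C^{r+1}\times C^{r+1}_k$ to $C^r\times C^r_k$. Its derivatives are bounded on bounded sets. With $\tilde U=\sum\varepsilon^n\tilde U_n$, define
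$$
\begin{aligned}
\Psi(\varepsilon,\tau)&=\Phi\big(\varepsilon,\varepsilon\tau,U^{\rm o}(\varepsilon\tau)+\tilde U\big)-\Phi\big(\varepsilon,\varepsilon\tau,U^{\rm o}(\varepsilon\tau)\big)\\
&=\int_0^1\partial_U\Phi\big(\varepsilon,\varepsilon\tau,U^{\rm o}(\varepsilon\tau)+\eta\tilde U\big)\tilde U\,d\eta .
\end{aligned}
$$
For finite sums with layer terms in $\mathcal D$, the second formula gives
$$
\|\partial_\varepsilon^j\Psi\|_{C^r\times C^r_k}\lesssim(1+\tau)^je^{-c\tau}\qquad\text{for small }\varepsilon\ge0\text{ and }\varepsilon\tau\le T. \tag{5.9}
$$

We require $\partial_\tau\tilde U_n=[\Psi]_n$. For $n=0$ this is (5.5). For $n\ge1$ it reads
$$
\partial_\tau\tilde w_n=S_n^w,\qquad \partial_\tau\tilde F_n=a\big(\mathcal L\tilde F_n+2Q(\tilde F_0,\tilde F_n)\big)+G_n+S_n^F, \tag{5.10}
$$
where
$$
G_n=2aQ(\tilde F_0,F_n(0))+\big(\partial_wN|_{t=0,w=0}\cdot(w_n(0)+\tilde w_n)\big)\,Q(M+\tilde F_0,M+\tilde F_0).
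$$
Here $(S^w_n,S^F_n)$ is $[\Psi]_n$ computed from the profiles of order below $n$ alone. It belongs to $\mathcal D$ by (5.9).

**Step 3: matching.** Given the profiles below order $n$, set
$$
\tilde w_n(\tau)=-\int_\tau^\infty S_n^w\,d\tau',\qquad m_n(\tau)=-\int_\tau^\infty\!\!\int\psi S_n^F\,dp\,d\tau'.
$$
Solve the interior problem with $w_n(0)=-\tilde w_n(0)$ and $\int\psi F_n(0)\,dp=-m_n(0)$. This determines $G_n\in\mathcal D$.

Next solve (5.10) with $\tilde F_n(0)=-F_n(0)$. By (2.4), every term on its right side except $S^F_n$ has zero moments. Hence $\int\psi\tilde F_n\,dp=m_n\in\mathcal D$, and Proposition 4.6(ii) gives $\tilde F_n\in\mathcal D$. This completes the induction.

Finally, truncate both series at order $J$. The initial condition holds exactly. Taylor's formula, (5.7) and (5.8) give $\varepsilon\partial_tU^{\rm o}-\Phi(\varepsilon,t,U^{\rm o})=O(\varepsilon^{J+1})$. Taylor's formula and (5.9) give $\partial_\tau\tilde U-\Psi=O(\varepsilon^{J+1})$, uniformly for $\tau\le T/\varepsilon$. Adding these and dividing by $\varepsilon$ proves the bound on the errors. The other bounds follow from the form of the sums and from $Q(M,M)=0$. ∎

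## 6. Uniform-in-$\varepsilon$ estimates on the remainder

Throughout this section $r\ge6$ and $\mathcal L=\mathcal L_{\lambda(t,x)}$.

**Lemma 6.1** (Local existence). *Fix $\varepsilon>0$. For data in $H^r\times H^r_k$ at any initial time in $[0,T)$, with $|w|\le\delta_0/2$, the equations in (3.2) have a unique local solution which is continuous in this space. Its lifespan within $[0,T]$ is bounded below in terms of $\varepsilon$ and the norm of the data. Nonnegativity of $F$ is preserved.*

*Proof.* We use the standard iteration for symmetric hyperbolic systems:
$$
\begin{aligned}
\partial_tw^{n+1}+A^i(w^n)E_iw^{n+1}&=B(w^n,\mathbf T[F^n]),\\
\partial_tF^{n+1}+X(w^n)F^{n+1}&=\varepsilon^{-1}N(w^n)Q(F^n,F^n).
\end{aligned}
$$
By (4.5) and $\|\mathbf T[F]\|_{H^r}\lesssim\|F\|_{r,k}$, the right sides are bounded on bounded subsets of $H^r\times H^r_k$. The energy estimate with symmetrizer $A^0$, together with (3.4) and (3.5), bounds the iterates in this space for a short time. Since $\partial_tw^n$ is bounded, the condition $|w^n|\le\delta_0$ also persists.

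The differences contract in $L^2\times H^0_k$. For the kinetic equation, this follows from (4.2) and
$$
\|(X(w)-X(w'))F\|_{0,k}\lesssim\|w-w'\|_{L^2}\|F\|_{C^1_k}.
$$
The same estimate proves uniqueness. The limit is bounded in $H^r\times H^r_k$. Its derivatives up to order $r$ solve linear hyperbolic or transport equations with bounded sources in $L^2$ or $H^0_k$. They are therefore continuous in time.

Finally, (3.4) and (5.1) give $\frac d{dt}\|F_-\|_{0,k}^2\le C_\varepsilon\|F_-\|_{0,k}^2$, which proves nonnegativity. ∎

**Lemma 6.2** ($L^2$ estimate). *Let $T'\le T$, and let $w\in C([0,T'];H^r)$ satisfy $\|w\|_{H^r}\le1$ and $|w|\le\delta_0$. Suppose that $G\in C([0,T'];H^0_k)$ solves*
$$
(\partial_t+X(w))G=\varepsilon^{-1}N(w)\mathcal LG+S,
$$
*with $S\in L^1([0,T'];H^0_k)$. Then, uniformly in $\varepsilon$ and $w$,*
$$
\|G(t)\|_{0,k}\lesssim\|G(0)\|_{0,k}+\int_0^t\|S\|_{0,k}\,dt'.
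$$

*Proof.* Let $(G_1,f)$ solve
$$
\begin{aligned}
(\partial_t+X)G_1&=\varepsilon^{-1}N\mathcal BG_1-f\,(\partial_t+X)\sqrt M+S,& G_1(0)&=G(0),\\
(\partial_t+X)f&=-\varepsilon^{-1}NLf+\varepsilon^{-1}NM^{-1/2}\mathcal AG_1,& f(0)&=0.
\end{aligned}
$$
Since $|(\partial_t+X)\sqrt M|\lesssim p^0\sqrt M$, multiplication by this function maps $H^0_0$ boundedly into $H^0_k$. For fixed $\varepsilon$, the system is thus a bounded perturbation of transport on $H^0_k\times H^0_0$, and has a unique solution. The sum $G_1+\sqrt Mf$ solves the equation for $G$, so it equals $G$.

Use (3.4), (4.6) and $L\ge0$, recalling that $N$ does not depend on $p$. We obtain
$$
\begin{aligned}
\frac d{dt}\|G_1\|_{0,k}&\le-\frac{c_1}\varepsilon\|G_1\|_{0,k}+C\big(\|G_1\|_{0,k}+\|f\|_{0,0}\big)+\|S\|_{0,k},\\
\frac d{dt}\|f\|_{0,0}&\le\frac{C_1}\varepsilon\|G_1\|_{0,k}+C\|f\|_{0,0}.
\end{aligned}
$$
The singular terms cancel in the inequality for $\|f\|_{0,0}+(C_1/c_1)\|G_1\|_{0,k}$. Gronwall's inequality completes the proof. ∎

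**Proof of Theorem 1.1.** Take the approximate solution of Proposition 5.3 of order
$$
J'=\max(2r+2,\ J+r+1).
$$
Let $(w,F)$ be the local solution of (3.2), and put $w_R=w-w^{\rm ap}$ and $F_R=F-F^{\rm ap}$. Define
$$
\mathcal N_j=\|w_R\|_{H^j}+\|F_R\|_{j,k},\qquad \mathcal E=\sum_{j=0}^r\varepsilon^j\mathcal N_j.
$$
Then $\mathcal E(0)=0$. We work on an interval on which
$$
\mathcal E\le\varepsilon^{2r+1}. \tag{6.1}
$$
On this interval, for small $\varepsilon$,
$$
|w|\le\delta_0/2,\qquad \|w\|_{H^r}\le1,\qquad \varepsilon^{-1}\mathcal N_r^2\le\varepsilon^{-2r-1}\mathcal E^2\le\mathcal E. \tag{6.2}
$$

*The kinetic remainder.* It satisfies $(\partial_t+X(w))F_R=\varepsilon^{-1}N(w)\mathcal LF_R+S$, where
$$
\begin{aligned}
S={}&\varepsilon^{-1}N(w)\,Q\big(2(F^{\rm ap}-M)+F_R,\,F_R\big)-\big(X(w)-X(w^{\rm ap})\big)F^{\rm ap}\\
&+\varepsilon^{-1}\big(N(w)-N(w^{\rm ap})\big)Q(F^{\rm ap},F^{\rm ap})-\mathcal R_F .
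\end{aligned}
$$
Every smooth coefficient $b$ satisfies
$$
b(w)=b(w^{\rm ap})+\partial_wb(w^{\rm ap})w_R+O_{H^r}(\mathcal N_r^2).
$$
In the terms linear in the remainder, we estimate the coefficients in $C^r$ or $C^r_k$ by (5.6). In the other terms we use the product estimates in $H^r$ and $H^r_k$. For $j\le r$ this gives
$$
\|S\|_{j,k}\lesssim\kappa\mathcal N_j+\varepsilon^{-1}\mathcal N_r^2+\varepsilon^{J'}.
$$

For $1\le|\alpha|=j\le r$, split each coefficient as $b(w^{\rm ap})+(b(w)-b(w^{\rm ap}))$. Then (3.5) and (4.5) give
$$
\|[D^\alpha,X(w)]F_R\|_{0,k}\lesssim\mathcal N_j+\mathcal N_r^2,\qquad \|[D^\alpha,N(w)\mathcal L]F_R\|_{0,k}\lesssim\mathcal N_{j-1}+\mathcal N_r^2.
$$
The second commutator carries a factor $\varepsilon^{-1}$ in the equation. This is absorbed by the weights, since $\varepsilon^{j-1}\mathcal N_{j-1}\le\mathcal E$. Apply Lemma 6.2 to each $\varepsilon^{|\alpha|}D^\alpha F_R$, and use (6.2). We find
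$$
\sum_{j\le r}\varepsilon^j\|F_R(t)\|_{j,k}\lesssim\int_0^t\big(\kappa\mathcal E+\varepsilon^{J'}\big)dt'. \tag{6.3}
$$

*The metric remainder.* It satisfies
$$
\partial_tw_R+A^i(w)E_iw_R=B(w,\mathbf T[F])-B(w^{\rm ap},\mathbf T[F^{\rm ap}])-\big(A^i(w)-A^i(w^{\rm ap})\big)E_iw^{\rm ap}-\mathcal R_w.
$$
After $j\le r$ spatial derivatives, the right side and the commutators are bounded in $L^2$ by $C(\mathcal N_j+\mathcal N_r^2+\varepsilon^{J'})$.

The first equation of (3.2) contains no singular term, so $\partial_tw$ is bounded uniformly in $\varepsilon$. Thus $A^0(w)$ and $A^i(w)$ are uniformly Lipschitz in $(t,x)$. The symmetric hyperbolic energy estimate now bounds $\sum_{j\le r}\varepsilon^j\|w_R\|_{H^j}$ by the right side of (6.3).

*Conclusion.* Since $\int_0^T\kappa\,dt\lesssim1$, Gronwall's inequality gives $\mathcal E\le C\varepsilon^{J'}$. For small $\varepsilon$ this strictly improves (6.1). By Lemma 6.1, the solution extends to $[0,T]$, with $F\ge0$ and
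$$
\mathcal N_r\le C\varepsilon^{J'-r}\le C\varepsilon^{J+1}.
$$
The profiles with $J<n\le J'$ contribute $O(\varepsilon^{J+1})$, so (1.8) holds. By Lemma 3.1, the solution satisfies (1.1). ∎

**Proof of Theorem 1.2.** Taking $J=0$ in (1.8) gives
$$
\|w^\varepsilon\|_{H^r}+\|F^\varepsilon-M-\tilde F_0(t/\varepsilon)\|_{r,k}\lesssim\varepsilon.
$$
The estimates follow from $w=(h,\partial_th,E_ih)$ and Proposition 5.2. ∎

## 7. Appendix: Two properties of Maxwellians

Both facts below are classical. We include proofs in the generality used above.

**Lemma 7.1.** *Let $F\in L^1_1$ be nonnegative and nonzero. There is a unique $\lambda\in\mathcal U$ with $\int\psi M_\lambda\,dp=\int\psi F\,dp$. It depends smoothly on these moments.*

*Proof.* Consider $\Theta(\lambda)=\int e^{\lambda\cdot\psi}dp-\lambda\cdot\int\psi F\,dp$ on $\mathbb R^5$. It is convex, lower semicontinuous, and finite exactly on the open set $\mathcal U$.

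It tends to $+\infty$ along every ray $\lambda+t\xi$ with $\lambda\in\mathcal U$ and $\xi\ne0$. Indeed, if $\xi\cdot\psi>0$ somewhere, the first term grows at least exponentially. Otherwise $\xi\cdot\psi<0$ almost everywhere, and the second term tends to $+\infty$.

Hence $\Theta$ attains its minimum in $\mathcal U$, and the moment equations hold there. The Hessian $\int\psi\otimes\psi M_\lambda\,dp$ is positive definite. This gives uniqueness and smooth dependence. ∎

**Lemma 7.2.** *Let $f\in L^1$ be nonnegative and nonzero. If $f(p')f(q')=f(p)f(q)$ holds $\mu$-almost everywhere, then $f$ is a Maxwellian.*

*Proof.* We adapt the vector field argument of Desvillettes [8]. By Fubini's theorem, $f(p)f(q)$ agrees almost everywhere with a function of the four-vector $p+q$.

Let $Z_{ab}$ be the Lorentz field with $Z_{ab}p^d=\epsilon_{abc}{}^dp^c$, where $\epsilon$ is the alternating tensor. The field $q^bZ_{ab}^{(p)}+p^bZ_{ab}^{(q)}$ annihilates $p+q$. Hence, in distributions,
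$$
q^bf(q)\,Z_{ab}f(p)+p^bf(p)\,Z_{ab}f(q)=0.
$$
The four functions $q^bf(q)$ are linearly independent. We may therefore choose $\chi_c\in C_c^\infty$ with $\int\chi_cq^bf\,dq=\delta^b_c$. Testing in $q$ gives
$$
Z_{ac}f=-f\,p^b\langle Z_{ab}f,\chi_c\rangle.
$$

Up to sign, the fields $Z_{ac}$ include the three boosts $p^0\partial_{p^j}$. So $\nabla_pf=fV$ for a smooth vector field $V$. It follows that $f$ is smooth. By uniqueness for ODEs along lines, it is everywhere positive. Thus $\log f$ is a smooth collision invariant, and every such function has the form $\lambda\cdot\psi$ [7, 11]. Integrability gives $\lambda\in\mathcal U$. ∎
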